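\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fA}{\mathfrak A}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
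\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bV}{\mathbb V}
\newcommand{\bZ}{\mathbb Z}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\us}{{\underline s}}\newcommand{\ut}{{\underline t}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\aff}{\mathrm{aff}}\newcommand{\rig}{\mathrm{rig}}
\newcommand{\der}{\mathrm{der}}\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sHom}{\mathscr Hom}\newcommand{\RHom}{R\mathscr Hom}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}

\title[The elliptic affine Hecke category]{Langlands duality for the elliptic affine Hecke category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an elliptic analogue of Bezrukavnikov's equivalence. For a simple, simply-connected group $G$, the convolution category of the affine flag variety in equivariant elliptic cohomology is identified, monoidally, with a family of tilting generators on a Steinberg stack of semistable bundles on the elliptic curve. This holds in every type and every characteristic, including for supersingular curves. When $G$ is not simply laced, the dual side consists of topologically non-trivial bundles for a larger simply laced group: $G_2$ is paired with $E_6$, and $F_4$ with $E_7$. As by-products, we obtain an elliptic Arkhipov--Bezrukavnikov--Ginzburg equivalence and an affine braid group action on the elliptic Grothendieck--Springer resolution.
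\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Ginzburg, Kapranov, and Vasserot \cite{GKV95,GKV97} proposed to carry the convolution constructions of geometric representation theory over to equivariant elliptic cohomology. For the Steinberg variety this was done by Zhao and Zhong \cite{ZZ}. They identified the convolution algebra with the elliptic affine Hecke algebra, and labelled its irreducible modules at non-torsion parameters by nilpotent Higgs bundles. Thus bundles on an elliptic curve behave as Langlands parameters. They also asked whether a Koszul duality with coherent sheaves lies behind this classification \cite[Question~8.3]{ZZ}.

Behind the classical Deligne--Langlands correspondence lies a theorem of Bezrukavnikov \cite{Be}: sheaves on the affine flag variety of $G$ are equivalent to coherent sheaves on the Steinberg variety of the dual group. Its companion for the affine Grassmannian is due to Arkhipov, Bezrukavnikov, and Ginzburg \cite{ABG}. Koszul dual forms of these theorems are found in \cite{Do,MR}, and modular and integral forms in \cite{BR24,DT}. For coefficients in $K$-theory see \cite{CK}.

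With elliptic coefficients, the closest earlier work is that of Devalapurkar \cite{Dev}. For simply laced $G$, he identifies an algebraic degeneration of the category of equivariant \emph{local systems} on the affine Grassmannian with quasi-coherent sheaves on the \emph{regular locus} of the elliptic Grothendieck--Springer resolution of \cite{BN}.

The present paper proves the elliptic versions of both theorems, in Koszul dual form. It goes beyond \cite{Dev} in three ways.
\begin{enumerate}
\item We obtain the whole dual stack, and not only its regular locus.
\item We treat the affine flag variety, together with its monoidal structure.
\item We treat all types. Outside the simply laced case, the dual stack is not a stack of bundles for the Langlands dual group.
\end{enumerate}
Our convolution algebra is that of the affine flag variety, so we do not answer the question of \cite{ZZ} as it is posed there. The main results are as follows.

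\subsection{The affine flag variety}
Let $G$ be a simple, simply-connected complex group with compact maximal torus $T$ and coroot lattice $\Lambda$. Let $E$ be an elliptic curve over an algebraically closed field $k$ of any characteristic, and put $\fA=E\otimes\Lambda$. A word $\us$ in the affine simple reflections gives a Bott--Samelson variety $Y_\us$ over the affine flag variety $\Fl$. Convolution in $T$-equivariant elliptic cohomology makes
\[\cH_\Fl=\bigoplus_{\us,\ut}\Xi_T(Y_\ut\times_\Fl Y_\us)\]
a sheaf of algebras on $\fA$. Its summands are the morphisms of a monoidal category, the \emph{elliptic affine Hecke category} (\S\ref{sec:Hecke}).

On the dual side we use a reductive group $H$ of simply laced type, a parabolic subgroup $P$, and a degree. If $G$ is simply laced, then $H$ has the type of $G$, $P$ is a Borel subgroup, and the degree is zero. If $G$ has type $B_n$, $C_n$, $F_4$, $G_2$, then $H$ has type $D_{2n}$, $D_{n+2}$, $E_7$, $E_6$ respectively, and the degree is non-trivial (\S\ref{subsec:datum}). Let $\cM$ be the stack of semistable $H$-bundles on $E$ of this degree with fixed determinant. Let $X\to\cM$ classify reductions to $P$ of slope zero, and put $\cZ=X\times_\cM X$. Both $X$ and $\cZ$ map to $\fA$, and $\RHom$ denotes the derived Hom sheaf on $\fA$. A subscript $0$ indicates complexes on which the center of $H^\der$ acts trivially.

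\begin{thm}[Theorems~\ref{thm:Hom} and~\ref{thm:equiv}]\label{thm:A}
There are objects $\cB_s\in D^b\Coh(\cZ)_0$, one for each affine simple reflection, whose convolution products $\cB_\us$ have the following properties.
\begin{enumerate}
\item $\RHom(\cB_\us,\cB_\ut)$ is concentrated in degree zero and is isomorphic to $\Xi_T(Y_\ut\times_\Fl Y_\us)$. These isomorphisms respect composition and the monoidal structures.
\item They induce an equivalence $D^b\Coh(\cZ)_0\cong\Perf(\cH_\Fl)$.
\end{enumerate}
\end{thm}

\subsection{The affine Grassmannian}
Define $\cH_\Gr$ in the same way, with fiber products taken over the affine Grassmannian.

\begin{thm}[Theorems~\ref{thm:Hom} and~\ref{thm:equiv}]\label{thm:B}
There are isomorphisms
\[\RHom(\cB_\us*\cO_X,\cB_\ut*\cO_X)\cong\Xi_T(Y_\ut\times_\Gr Y_\us),\]
compatible with composition and with the action of the Hecke category. They induce an equivalence $D^b\Coh(X)_0\cong\Perf(\cH_\Gr)$.
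\end{thm}

\subsection{The method}
The technical core is Theorem~\ref{thm:braid}. It constructs an affine braid group action, up to line bundles on $\fA$, and proves a vanishing theorem for it. Both come from one estimate on the weights of local cohomology along the Bruhat strata of $\cZ$. Estimates of this kind go back to Teleman \cite{Te} and Halpern-Leistner \cite{HL}, and the link between mapping stacks from $E$ and elliptic cohomology is developed in \cite{ST,BK}. The braid group action is modelled on that of Bezrukavnikov and Riche \cite{BR12}.

We then compare both sides with Soergel bimodules, following the strategy of Dodd \cite{Do} and Mautner--Riche \cite{MR}. As in \cite{Dev}, the Kostant section is replaced by the section of Friedman and Morgan \cite{FM}. That the coarse moduli spaces of twisted bundles are governed by folded root systems was found by Schweigert \cite{Sch}. We do not use the equivalences of \cite{ABG,Be}.

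\subsection*{Notations}
The Weyl group of $G$ is $W$, with simple reflections $S$ and simple roots $\alpha_s$. The affine Weyl group $W_\aff=\Lambda\rtimes W$ has simple reflections $S_\aff=S\cup\{s_0\}$, and $-\alpha_{s_0}$ is the highest root. Translations are written $t_\lambda$. The group $W_\aff$ acts on $\fA$ through $W$. For a root $\alpha$, let $D_\alpha$ be the kernel of $\alpha:\fA\to E$, and write $D_s=D_{\alpha_s}$.

The base ring $R$ is either $k$, or a complete discrete valuation ring with residue field $k$ and fraction field $F$ of characteristic zero. The curve $E$ is defined over $R$ and is identified with its dual. Let $K$ be the function field of $\fA$. On the dual side, fiber products and functors are derived, and derived categories are stable $\infty$-categories. Generation always means generation as a thick subcategory.

\section{The elliptic affine Hecke category}\label{sec:Hecke}
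In this section we give an algebraic and a topological construction of the Hecke category, and show that they agree.

\subsection{The algebraic construction}
Let $s\in S_\aff$. As $G$ is simply-connected, some character $\omega$ has $\omega(\alpha_s^\vee)=1$. With $\fA'=E\otimes(\Lambda/\bZ\alpha_s^\vee)$, the pair $(\omega,s\omega)$ gives
\begin{equation}\label{eq:quot}
\fA\cong E^2\times_E\fA',\qquad \fA/s\cong E^{(2)}\times_E\fA',
\end{equation}
where $E^2$ and the symmetric square $E^{(2)}$ map to $E$ by addition. Hence $\fA\to\fA/s$ is flat of degree two, with dualizing sheaf $\cO(D_s)$.

Let $\cS$ be the direct image of $\cO_\fA$ on $\fA/W$. By \eqref{eq:quot}, the bimodule $B_s=\cS\otimes_{\cS^s}\cS$ consists of pairs of functions that agree on $D_s$. For $\us=(s_1,\dots,s_n)$, put $B_\us=B_{s_1}\otimes_\cS\cdots\otimes_\cS B_{s_n}$.

For $x\in W_\aff$, let $K_x$ be $K$ with the right action twisted by $x$, placed in degree $x$. The decompositions $K\otimes B_s=K_1\oplus K_s$ give a $W_\aff$-grading on $K\otimes B_\us$. The following is an elliptic version of a definition of Abe \cite{Abe}.

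\begin{definition}
Let $\cH_\Fl(\us,\ut)$ be the sheaf of left $\cS$-linear maps $B_\us\to B_\ut$ that preserve the $W_\aff$-grading over $K$. Let $\cH_\Gr(\us,\ut)$ be the sheaf of those that preserve the coarser grading by $W_\aff/W$.
\end{definition}

We regard these as coherent sheaves on $\fA$. Sections of $\cH_\Fl(\us,\ut)$ are automatically right $\cS$-linear. Over each $W$-stable open subset of $\fA$, the tensor product therefore makes the words into a monoidal category, and the sheaves $\cH_\Gr(\us,\ut)$ define a module category over it.

Let $\cH$ be $\cH_\Fl$ or $\cH_\Gr$, that is, the direct sum over all pairs of words. It has idempotents $e_\us$. We write $\Perf(\cH)$ for the subcategory of the derived category of quasi-coherent right $\cH$-modules generated by the $V\otimes e_\us\cH$, with $V$ a vector bundle on $\fA$.

\subsection{The convolution construction}
Over an \'etale chart of $\cM_{1,1}$, let $\cE_T$ be the $T$-equivariant elliptic cohomology of \cite{Lu,GM}. It satisfies the K\"unneth formula, and it sends the sphere of a virtual complex representation to a line bundle in even degrees.

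Let $Y,Y'$ be smooth projective varieties with an action of the complexified torus, and let $Z\subseteq Y'\times Y$ be closed and invariant. As in \cite{GKV95} and \cite[\S4.6]{ZZ}, let $\Xi_T(Z)$ be $\cE^0_T$ of $Y'\times Y$ with supports in $Z$, twisted by the inverse Thom sheaf of $TY$. When $\cE_T(Y)$ is even and locally free, Atiyah duality gives
\[\Xi_T(Y'\times Y)=\sHom(\cE^0_T(Y),\cE^0_T(Y')),\]
and forgetting supports takes convolution to composition. Our curve $E/R$ is pulled back from some \'etale chart, and we define $\Xi_T$ over $R$ by base change.

\begin{prop}\label{prop:conv}
Let $\mathrm F$ be $\Fl$ or $\Gr$. Then $\Xi_T(Y_\ut\times_{\mathrm F}Y_\us)\cong\cH_{\mathrm F}(\us,\ut)$, compatibly with composition. This sheaf is a subbundle of $\sHom(B_\us,B_\ut)$, and its formation commutes with the base change $R\to k$.
\end{prop}
\begin{proof}
Work first over the chart. The compact form of the minimal parahoric subgroup of type $s$ is, as a $T\times T$-space, the double mapping cylinder of $T\leftarrow T\times^{\ker\alpha_s}T\to sT$. By Mayer--Vietoris and induction on the length of $\us$, the sheaf $\cE_T(Y_\us)$ is even and $\cE_T^0(Y_\us)=B_\us$. The fixed points of $Y_\us$ index the summands $K_x$ of $K\otimes B_\us$, and $x$ is the image of the fixed point in $\Fl$.

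Write $f:Y_\us\to\mathrm F$, $f':Y_\ut\to\mathrm F$, and $Z=Y_\ut\times_{\mathrm F}Y_\us$. Given a fixed point $x\in\mathrm F$, choose a generic cocharacter of the torus extended by loop rotation for which the attracting set of $x$ is $\{x\}$. Then $f^{-1}(x)$ and $f'^{-1}(x)$ are closed unions of Bia{\l}ynicki-Birula cells. A $T$-stable unipotent subgroup $N_x$ of the Iwahori group acts simply transitively on the Schubert cell of $x$. Over this cell, the pair $(Y_\ut\times Y_\us,Z)$ is isomorphic to
\[N_x\times\big(Y_\ut,f'^{-1}(x)\big)\times f^{-1}(x).\]
So $Y_\ut\times Y_\us$ is paved by representations of $T$, and $Z$ is a closed union of cells.

Each cell contributes a line bundle in even degrees to cohomology with supports. Hence $\Xi_T(Z)$ is a subbundle of $\sHom(B_\us,B_\ut)$. The weights of the cells are roots, so away from the $D_\alpha$ this subbundle is spanned by the classes of the fixed points of $Z$. Both statements persist under base change to $R$ or $k$. A subbundle is determined by its generic fiber, and here that fiber consists of the maps preserving the grading.
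\end{proof}

\section{The elliptic Steinberg stack}
In this section we define the dual stacks and describe their geometry in rank one.

\subsection{The dual root datum}\label{subsec:datum}
We attach to $G$ a simply laced root system with simple roots $\beta_i$, numbered as in Bourbaki, a set $I$ of nodes, an integer $d$, and a coweight $\nu$. Its roots are identified with its coroots.
\[
\begin{array}{c|c|c|c|c}
G&H&I&d&\nu\\ \hline
A_n,D_n,E_n&\text{same type}&\emptyset&1&0\\
B_n\ (n\ge3)&D_{2n}&1,3,\dots,2n-1&2&\frac12\sum_{i\in I}\beta_i\\
C_n\ (n\ge2)&D_{n+2}&n+1,\,n+2&2&\frac12\sum_{i\in I}\beta_i\\
F_4&E_7&2,5,7&2&\frac12\sum_{i\in I}\beta_i\\
G_2&E_6&1,3,5,6&3&\frac13(\beta_1+2\beta_3+\beta_5+2\beta_6)
\end{array}
\]
Let $Q$ be the root lattice and $Q_I$ the span of the $\beta_i$, $i\in I$. Let $\Lambda'$ be the weight lattice modulo $Q_I$. The following facts are read off from the diagrams.
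\begin{enumerate}
\item[(a)] Each component of $I$ has type $A_{d-1}$, and $\nu$ generates the fundamental group of its adjoint group.
\item[(b)] For $j\notin I$, the component of $j$ in $I\cup\{j\}$ has type $A_{2m-1}$ with $m\in\{1,d\}$, and $j$ is its middle node.
\item[(c)] In standard coordinates on that component, put
\[a_j=\epsilon_1+\dots+\epsilon_m-\epsilon_{m+1}-\dots-\epsilon_{2m}.\]
This element is orthogonal to $Q_I$. The nodes $j\notin I$ correspond to the elements $s\in S$ in such a way that $\Lambda=Q/Q_I$, $\alpha_s^\vee=\beta_j$, and $\alpha_s=\langle a_j,-\rangle$.
\item[(d)] The $a_j$ span a saturated sublattice of $Q$. So the $\alpha_s$ map $\Lambda'$ onto the coweight lattice $\Lambda_{\rm ext}$ of $G$, with finite kernel.
\end{enumerate}

Let $H$ be a split reductive group over $R$ whose center is a torus and whose derived group is simply-connected of the listed type. Lift $\nu$ to a cocharacter of $H$. Let $L$ be the standard Levi subgroup of type $I$. Let $P=LN$ be the parabolic subgroup for which $N$ has \emph{negative} roots, and let $N^+$ be the opposite radical. Define $L_s$, $P_s$, $N_s^+$ similarly from $I\cup\{j\}$. Let $C\subseteq C_L$ be the centers of $H^\der$ and $L\cap H^\der$. The character groups of $C_L$ and $C_L/C$ are $\Lambda'$ and $\Lambda$.

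\begin{lemma}\label{lem:roots}
The stabilizer of $\{\beta_i\}_{i\in I}$ in the Weyl group of $H$ is $W$, and it fixes $\nu\in\pi_1(L)$. The non-zero weights of $C_L$ on $\fh$ are the coroots of $G$.
\end{lemma}
\begin{proof}
The element exchanging the two blocks in (c) stabilizes $I$ and acts on $\Lambda$ as $s$. These elements reflect in all the walls of the dominant chamber cut out by the restricted roots, so they generate a group that is transitive on chambers. An element stabilizing both $I$ and the dominant chamber preserves the positive roots, and is trivial. So the stabilizer is $W$. Every restricted root is conjugate to a multiple of some $\beta_j$, and by (b) the multiple is $\pm1$. Finally, $s\nu=\nu$ because $\langle a_j,\nu\rangle=0$.
\end{proof}

We write $\fh_\gamma$ for the weight space of a coroot $\gamma$, and identify it with the corresponding vector subgroup of $H$.

\subsection{Reminder on semistable bundles}
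Let $\xi$ be the $H^\ab$-bundle $\nu(\cO(0))$ on $E$. Every bundle for a subgroup of $H$ containing $L$ is understood to come with an isomorphism between the induced $H^\ab$-bundle and $\xi$.

Let $\cM$ be the stack of semistable $H$-bundles. Let $X_L$, $X$, $X_s$ be the stacks of $L$-, $P$-, $P_s$-bundles whose Levi bundle is semistable of degree $\nu$. These stacks are smooth over $R$, and there are maps
\[X_L\xrightarrow{z}X\xrightarrow{\pi_s}X_s\to\cM,\qquad q:X\to X_L\to\fA.\]
The last arrow takes the induced $L^\ab$-bundle and divides it by $\nu(\cO(0))$. It is $W$-equivariant. We use three known results.
\begin{enumerate}
\item[\textbf{B}1] For coprime $r>0$ and $e$, a Fourier--Mukai autoequivalence identifies families of semistable bundles of rank $nr$ and degree $ne$ with families of torsion sheaves of length $n$. It can be normalized so that, for $n=1$, the bundle $V$ goes to the skyscraper sheaf at $\det V\otimes\cO(-e\cdot0)$. See \cite[Ch.~14]{Po}.
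\item[\textbf{B}2] In every characteristic, an irreducible representation takes a semistable principal bundle on $E$ to a semistable vector bundle \cite{RR,Sun}.
\item[\textbf{B}3] A $P$- or $P_s$-bundle of degree $\nu$ has semistable Levi bundle if and only if the induced $H$-bundle is semistable. Over a field of characteristic zero, $X\to\cM$ is surjective, and $q$ identifies the coarse moduli space of $\cM$ with $\fA/W$. See \cite{Fr16,Fr17}.
\end{enumerate}
Let $Z(H)$ be the center of $H$. Characters of $L/Z(H)$ vanish on $\nu$. By \textbf{B}2, at a point of $X$ every representation of $P/Z(H)$ gives a semistable bundle of degree zero. We denote such a bundle by the same letter as the representation.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The maps $X\to\cM$ and $X_s\to\cM$ are representable and proper.
\item The bundles in $X_L$ are stable, and $X_L\to\fA$ is a $C_L$-gerbe. Taking $C_L$-weights gives an exact sequence $0\to\Pic\fA\to\Pic X_L\to\Lambda'\to0$.
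\item $R\Gamma(E,\fh_{\alpha^\vee})$ vanishes away from $D_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \textbf{B}3, the fibers parametrize sections of a flag bundle, of relative anticanonical degree zero. A limit of such sections is a section together with vertical curves. The section has non-negative degree by semistability, and vertical curves have positive degree. So there are no vertical curves.

(2) Extend the standard representation of each factor $\SL_d$ of $L^\der$ to $L$. This exhibits $L$ as the fiber product of $\prod\GL_d$ and $L^\ab$ over $\prod\Gm$. By (a), the associated rank $d$ bundles have degree prime to $d$. The first two claims now follow from \textbf{B}1. The spaces of sections of the Fourier--Mukai transforms are line bundles on $X_L$. The same construction applies to characters of $L$, and the weights of all these line bundles generate $\Lambda'$.

(3) By $W$-equivariance we may assume that $\alpha=\alpha_s$. Then $\fh_{\alpha^\vee}=\sHom(V,V')$, where $V,V'$ are stable of the same rank $m$ and the same degree. They are isomorphic exactly when $\det V\cong\det V'$, that is, on $D_s$.
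\end{proof}

We write $\cO(\lambda)$ for any line bundle of weight $\lambda$ on $X_L$, and for its pull-back to $X$.

\subsection{The Bruhat stratification}
Put $\cZ=X\times_\cM X$. For the next lemma compare \cite{Fr16}.

\begin{lemma}\label{lem:Bruhat}
At any geometric point of $\cZ$, the relative position of the two reductions is constant along $E$ and lies in $W$.
\end{lemma}
\begin{proof}
The reductions give subbundles $\fp_1,\fp_2\subseteq\fh$. All three bundles are semistable of degree zero, and such bundles form an abelian category. So $\fp_1\to\fh/\fp_2$ has constant rank. The dimension of the Bruhat cell is then constant along $E$, and hence so is the cell.

Let $w$ be the minimal representative of the double coset. The Levi bundle of the first reduction acquires a reduction to the parabolic subgroup $L\cap wPw^{-1}$. Its adjoint bundle is the image of $\fp_1\cap\fp_2$ in $\mathfrak l$, which has degree zero. By stability this parabolic subgroup is $L$. So $w$ stabilizes $I$.
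\end{proof}

Thus $\cZ$ is stratified by smooth stacks $\cZ_w$, $w\in W$, where $\cZ_w$ classifies $(P\cap wPw^{-1})$-bundles whose Levi bundle is in $X_L$. The stratum $\cZ_w$ lies over the graph of $w$ in $\fA\times\fA$. In particular, a $W$-stable open subset of $\fA$ has the same preimage under the two projections, and all constructions below can be restricted to it.

As $X$ is smooth over $R$ and proper over $\cM$, convolution makes $D^b\Coh(\cZ)$ a monoidal category acting on $D^b\Coh(X)$. The unit is $\one=\delta_*\cO_X$, with $\delta$ the diagonal. Bundles on $\fA$ or $X_L$ are viewed as objects supported on the diagonal. The diagonalizable group $C$ acts on every complex, and we put $\cC=D^b\Coh(\cZ)_0$. The sheaf $\RHom$ is the direct image of the internal Hom to $\fA$, along the first projection.

\subsection{Rank-1 case}
Let $\widetilde\gl_2\to\gl_2$ be the Grothendieck--Springer map over $\bZ$, and let $\gl_2'\to\gl_2$ be the double cover that orders the eigenvalues. The following facts are standard. The map $\widetilde\gl_2\to\gl_2'$ is a small resolution. It is an isomorphism away from the scalar matrices, and $\gl_2'$ is singular at the scalars. The product $\widetilde\gl_2\times_{\gl_2}\widetilde\gl_2$ is classical and reduced. It is the union of the diagonal and the graph of the flop, which meet in the divisor of that graph where the two lines coincide. Either projection makes the graph a blow-up with smooth center, and its structure sheaf is an invertible kernel \cite{BO,BR12}.

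\begin{lemma}\label{lem:model}
For $s\in S$, the map $q$ descends to a map $X_s\to\fA/s$. Locally in the smooth topology of $X_s$, the diagram $X\to X_s\times_{\fA/s}\fA\to X_s$ is a flat base change of $\widetilde\gl_2\to\gl_2'\to\gl_2$.
\end{lemma}
\begin{proof}
Extend to $L_s$ the standard representation of the factor $\SL_{2m}$ in (b). This gives a family $\mathcal V$ of semistable bundles of rank $2m$ over $X_s$, and $X$ classifies subbundles $V\subset\mathcal V$ of rank $m$ and the same slope. By \textbf{B}1, the bundle $\mathcal V$ corresponds to a torsion sheaf $\mathcal T$ of length two, and $V$ to a subsheaf of length one. The support of $\mathcal T$ and the induced $L_s^\ab$-bundle define the map to $\fA/s$, by \eqref{eq:quot}.

The homomorphism $P_s\to\GL_{2m}\times_{\Gm}L_s^\ab$ is smooth and surjective, so it induces a smooth map on stacks of bundles. Multiplication by $2m$ on $E$ is flat. It follows that tensoring $\mathcal V$ with line bundles of degree zero gives a flat map from $X_s\times E$ to the stack of torsion sheaves of length two. An \'etale coordinate on $E$ identifies this stack, \'etale locally, with $\gl_2/\GL_2$.
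\end{proof}

Let $\cB_s$ be the structure sheaf of $X\times_{X_s}X\subseteq\cZ$. It is the kernel of $\pi_s^*\pi_{s*}$. By the lemma and \eqref{eq:quot}, the dualizing complex of $\pi_s$ is $\cO(D_s)$, so $\cB_s*\cO(D_s)$ is the kernel of $\pi_s^!\pi_{s*}$. Let $\nabla_s$ be the cone of the unit of adjunction.

\begin{lemma}\label{lem:rank1}
\begin{enumerate}
\item The object $\nabla_s$ is invertible, and there are triangles
\begin{equation}\label{eq:tri}
\one\to\cB_s*\cO(D_s)\to\nabla_s,\qquad \nabla_s^{-1}\to\cB_s\to\one.
\end{equation}
\item We have $\nabla_s=\cO_{\overline\cZ_s}(D_s)$ and $\nabla_s*\cO_X=\cO(D_s)$. Conjugation by $\nabla_s$ acts on $\Pic\fA$ as $s$.
\item Every $\lambda\in\Lambda'$ with $\alpha_s(\lambda)=0$ is the weight of a line bundle commuting with $\nabla_s$.
\item There are line bundles $\ell',\ell$ of weights $\lambda$, $\lambda-\alpha_s^\vee$, with $\alpha_s(\lambda)=1$, such that $\ell'\cong\nabla_s*\ell(-D_s)*\nabla_s$.
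\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:model}, $X\times_{X_s}X$ is the union of the diagonal and $\overline\cZ_s$, and the latter lies over the graph of $s$. The image of the unit is the annihilator of the ideal of the diagonal, which is the ideal of $\overline\cZ_s$. This and the blow-up description give (2). The left adjoint of $\nabla_s$ is the fiber of $\cB_s\to\one$. It is an inverse, since this can be checked in the local model. So (1) holds, and $\nabla_s^{-1}$ is the ideal of the diagonal in $\overline\cZ_s$.

Let $\ell\subset H^0(\mathcal T)$ be the line defined by the subsheaf, and let $\ell'$ be the quotient. Their weights are $\epsilon_{2m}$ and $\epsilon_1$. On $\overline\cZ_s$, the natural map $\mathrm{pr}_1^*\ell\to\mathrm{pr}_2^*\ell'$ cuts out the diagonal. Hence $\ell*\cO_{\overline\cZ_s}\cong\nabla_s^{-1}*\ell'$, which is (4).

Line bundles pulled back from $X_s$ commute with $\nabla_s$. They include $\ell\otimes\ell'$ and the line bundles attached to characters of $L_s$ and to its other simple factors. The weights of these are killed by $\alpha_s$, and together with $\epsilon_1$ they generate $\Lambda'$. This proves (3).
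\end{proof}

\section{Braid relations and a vanishing theorem}
In this section we compute morphisms out of the unit object by estimating weights.

\subsection{Local cohomology along the strata}
Put $\Lambda_+=\sum_{s\in S}\bZ_{\ge0}\,\alpha_s^\vee$. A complex on the gerbe $X_L$ is the direct sum of its $C_L$-weight components. We call it \emph{positive} if all its weights lie in $\Lambda_+$. Its component of weight zero is a complex on $\fA$.

Let $\cY=X_L\times_\cM X$ and $\cY^s=X_L\times_\cM X_s$. Their fibers over a bundle $\cL\in X_L$ are derived schemes of sections of $\cL\times^LH/P$ and $\cL\times^LH/P_s$. Let $\cY_w\subseteq\cY$ be the preimage of $\cZ_w$. Given $\cF\in\cC$, pull it back to $\cY$, take local cohomology along $\cY_w$, and push forward to $X_L$. Call the result $\Gamma_w\cF$, and let $\phi_w\cF$ be its component of weight zero. Let $\cC_+\subseteq\cC$ be the thick subcategory of those $\cF$ for which every $\Gamma_w\cF$ is positive.

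For a coroot $\gamma$, let $\bV_\gamma\to X_L$ be the derived scheme of sections of $\fh_\gamma$. We have $R\Gamma(E,\fh_\gamma)=[V^0\to V^1]$, where $V^0=H^0(\fh_\gamma(0))$ and $V^1=\fh_\gamma(0)|_0$ are bundles of weight $\gamma$ and of equal rank. So $\bV_\gamma$ is affine over $X_L$, and the Koszul complex shows the following.
\begin{itemize}
\item $\cO(\bV_\gamma)$ has weights in $\bZ_{\le0}\gamma$, with $\cO$ in weight zero.
\item The relative dualizing complex is pulled back from a line bundle of weight zero.
\item Its local cohomology along the zero section is the graded dual $\cO(\bV_\gamma)^*$.
\end{itemize}

\begin{prop}\label{prop:weights}
The category $\cC_+$ contains $\one$. It is stable under right convolution with $\Pic\fA$ and with $\nabla_s^{\pm1}$, $s\in S$. For $\cF\in\cC_+$ and $w<ws$:
\begin{enumerate}
\item there is a functorial isomorphism $\phi_w(\cF*\nabla_s)\cong\phi_{ws}\cF$;
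\item if $\phi_w\cF=\phi_{ws}\cF=0$, then $\phi_{ws}(\cF*\nabla_s)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $\Gamma_1\one=\cO$, and $\Gamma_w\one=0$ for $w\ne1$. A line bundle on $\fA$ is trivial on a $W$-stable neighbourhood of any orbit, so twisting by it preserves $\cC_+$.

Let $\pi:\cY\to\cY^s$ be the projection and put $\cG=\pi_*(\cF|_\cY)$. Then $(\cF*\nabla_s)|_\cY$ is the cone of $\cF|_\cY\to\pi^!\cG$. Let $\cY^s_w$ be the locus of sections lying in $PwP_s/P_s$, and let $\Gamma\cG$ be the local cohomology of $\cG$ along it, pushed to $X_L$. By Lemma~\ref{lem:Bruhat}, the preimage of $\cY^s_w$ is the union of its closed part $\cY_w$ and its open part $\cY_{ws}$. We get a triangle
\begin{equation}\label{eq:loc}
\Gamma_w\cF\to\Gamma\cG\to\Gamma_{ws}\cF,
\end{equation}
so $\Gamma\cG$ is positive.

Let $y\in\{w,ws\}$ and $\gamma=y\alpha_s^\vee$. The decomposition $N^+=N_s^+\rtimes\fh_{\alpha_s^\vee}$ gives an $L$-equivariant isomorphism of open cells
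\[yN^+P/P\cong(yN_s^+P_s/P_s)\times\fh_\gamma.\]
The sections lying in these cells form open neighbourhoods of $\cY_y$ and $\cY^s_w$, on which $\pi$ is the projection along $\bV_\gamma$. The orbit $PyP/P$ is spanned by the negative root directions. If $y=ws$, then $\gamma<0$ and $\cY_y=\cY_w^s\times\bV_\gamma$. If $y=w$, then $\gamma>0$ and $\cY_y=\cY^s_w\times\{0\}$. The K\"unneth formula gives
\[\Gamma_{ws}\pi^!\cG\cong\Gamma\cG\otimes\cO(\bV_{-w\alpha_s^\vee}),\qquad \Gamma_w\pi^!\cG\cong\Gamma\cG\otimes\cO(\bV_{w\alpha_s^\vee})^*,\]
the first up to a line bundle of weight zero. In both formulas the second factor is positive, with $\cO$ in weight zero. Together with \eqref{eq:tri} and \eqref{eq:loc}, this proves stability and (2).

The zero section of $\bV_{w\alpha_s^\vee}$ gives a section of $\pi$. Hence the composite of the inclusion $\Gamma\cG\otimes\cO\to\Gamma_w\pi^!\cG$ with the trace $\Gamma_w\pi^!\cG\to\Gamma\cG$ is the identity. So the trace is an isomorphism in weight zero. By the triangle identity, its composite with $\Gamma_w\cF\to\Gamma_w\pi^!\cG$ is the first arrow of \eqref{eq:loc}. Taking cones in weight zero gives (1).
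\end{proof}

\begin{lemma}\label{lem:push}
\begin{enumerate}
\item Let $\cK$ be a bounded below complex on $X$ with coherent cohomology. If $z^*\cK$ is positive, then $q_*\cK$ is its component of weight zero.
\item For $\cF\in\cC_+$ we have $\RHom(\one,\cF)\cong\phi_1\cF$, and $\RHom(\one,\cO(\lambda)*\cF)=0$ for all non-zero $\lambda\in\Lambda_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $X^\square\to X$ classify reductions to $L$ of the fiber at $0\in E$. Since $H^0(\fh_\gamma(-0))=0$, the map $X^\square\to X_L$ is an iterated torsor under the vector bundles $H^1(\fh_\gamma(-0))$, $\gamma<0$. Its ring of functions is thus locally a polynomial ring on variables of non-zero weights in $\Lambda_+$, and $z$ lifts to the zero section.

Let $M$ be the graded complex over this ring defined by $\cK$. For a variable $u$, the quotient $H^i(M)/u$ embeds in $H^i$ of the cone of $u$. Applying the graded Nakayama lemma one variable at a time, we see that $M$ is positive. Then $M$ and $z^*\cK$ agree in weight zero. The \v Cech complex of the smooth cover $X^\square\to X$ has terms locally of the form $M\otimes\cO(N)^{\otimes n}$. As $\cO(N)$ is positive with only constants in weight zero, the weight zero part of this cosimplicial object is constant. This proves (1).

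(2) We have $\RHom(\one,\cO(\lambda)*\cF)=q_*(\cO(\lambda)\otimes\delta^!\cF)$. The map $z$ has finite Tor-dimension, so $z^*$ commutes with $\delta^!$. The sections lying in $N^+P/P$ form an open neighbourhood $\prod_{\gamma>0}\bV_\gamma$ of $\cY_1$. If $\mathcal R$ is its ring of functions, then
\[z^*\delta^!\cF=R\Hom_{\mathcal R}(\cO,\Gamma_1\cF).\]
The $\mathcal R$-module $\cO$ has a semi-free resolution with one generator of weight zero, all other generators having non-zero weights in $-\Lambda_+$. So $z^*\delta^!\cF$ is positive, with $\phi_1\cF$ in weight zero. Now apply (1).
\end{proof}

\begin{corollary}\label{cor:finite}
For $w\in W$ with reduced word $(s_1,\dots,s_n)$, the object $\nabla_w=\nabla_{s_1}*\cdots*\nabla_{s_n}$ depends only on $w$. We have $\RHom(\one,\one)=\cO_\fA$, and $\RHom(\one,\nabla_w)=0$ for $w\ne1$.
\end{corollary}
\begin{proof}
For $\cF\in\cC_+$, Lemma~\ref{lem:push} and Proposition~\ref{prop:weights}(1) give
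\[\RHom\big((\nabla_{s_1}*\cdots*\nabla_{s_n})^{-1},\cF\big)\cong\phi_1(\cF*\nabla_{s_1}*\cdots*\nabla_{s_n})\cong\phi_{w^{-1}}\cF.\]
The inverse on the left lies in $\cC_+$, so the Yoneda lemma gives the first claim. By Proposition~\ref{prop:weights} and induction on $n$, we have $\phi_y\nabla_w=0$ for $y\ne w$. This gives the rest.
\end{proof}

\subsection{The affine braid group}\label{subsec:braid}
We use the Bernstein presentation of the braid group of $\Lambda_{\rm ext}\rtimes W$ \cite[\S1.1]{BR12}. It is generated by elements $T_s$, $s\in S$, which satisfy the braid relations, and by a copy $\{\theta_\lambda\}$ of $\Lambda_{\rm ext}$, subject to
\[T_s\theta_\lambda=\theta_\lambda T_s\quad\text{if }\alpha_s(\lambda)=0,\qquad \theta_\lambda=T_s\theta_{s\lambda}T_s\quad\text{if }\alpha_s(\lambda)=1.\]
For dominant $\lambda$ we have $\theta_\lambda=T_{t_\lambda}$.

Let $\Pi$ be the group of isomorphism classes of invertible objects of $D^b\Coh(\cZ)$ generated by $\Pic X_L$ and the $\nabla_s$, $s\in S$. Let $\Pi'$ be the kernel of $\Pic X_L\to\Lambda_{\rm ext}$. By Lemma~\ref{lem:rank1}(2),(3), it is normal in $\Pi$. Lemma~\ref{lem:rank1}(3),(4) and Corollary~\ref{cor:finite} show that $T_s\mapsto\nabla_s$, $\theta_\lambda\mapsto\cO(\lambda)$ defines a homomorphism to $\Pi/\Pi'$.

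In the extended braid group, $T_{s_0}$ is conjugate to some $T_s$ with $s\in S$. In types $A_1$ and $C_n$ one conjugates by an element of length zero, and in the other types one uses a braid relation of length three. Choose $b\in\Pi$ lifting the image of a conjugating element, and define
\[\cB_{s_0}=b*\cB_s*b^{-1},\qquad \nabla_{s_0}=b*\nabla_s*b^{-1}.\]
We shall adjust $b$ by a line bundle on $\fA$ in \S\ref{subsec:kappa}. The group $C$ acts on each element of $\Pi$ by a character, so both objects lie in $\cC$. Let $\Pi_0\subseteq\Pi$ be the subgroup of objects lying in $\cC$.

\begin{theorem}\label{thm:braid}
The objects $\nabla_s$, $s\in S_\aff$, satisfy the braid relations in $\Pi_0/\Pic\fA$. For $\lambda\in\Lambda$, the element $\theta_\lambda$ maps to $\cO(\lambda)$. If $\nabla_x$ is any object representing the image of $T_x$, then
\[\RHom(\one,\nabla_x)=0\quad(x\ne1),\qquad \RHom(\cO_X,\nabla_x*\cO_X)=0\quad(x\notin W).\]
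\end{theorem}
\begin{proof}
Since $\Lambda$ embeds in $\Lambda_{\rm ext}$, we have $\Pi_0\cap\Pi'=\Pic\fA$. So $\Pi_0/\Pic\fA$ embeds in $\Pi/\Pi'$, which proves the first two claims.

The case $x\in W$ is Corollary~\ref{cor:finite}. Otherwise $x\in Wt_\lambda W$ with $\lambda\ne0$ dominant, so that $\lambda\in\Lambda_+$. Then $\nabla_x\cong c*\cO(\lambda)*c'$, where $c,c'$ are products of line bundles on $\fA$ and objects $\nabla_s^{\pm1}$ with $s\in S$. Over each $W$-stable open set, conjugation by $c$ gives
\[R\Hom(\one,\nabla_x)\cong R\Hom(\one,\cO(\lambda)*c'*c).\]
This vanishes by Lemma~\ref{lem:push}(2), as $c'*c\in\cC_+$. Moreover, $c^{-1}*\cO_X$ and $c'*\cO_X$ are line bundles pulled back from $\fA$, by Lemma~\ref{lem:rank1}(2). The last claim therefore follows from $q_*\cO(\lambda)=0$, which is a case of Lemma~\ref{lem:push}(1).
\end{proof}

We call an object \emph{$\nabla$-filtered} if it is an iterated extension of objects $\nabla_x$. Any representatives modulo $\Pic\fA$ are allowed, but no shifts. By \eqref{eq:tri}, each $\cB_s$ is an extension of invertible objects, so it has left and right duals.

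\begin{corollary}\label{cor:filt}
Every convolution product of objects $\cB_s$, $s\in S_\aff$, and their left and right duals is $\nabla$-filtered. If $\us$ is a reduced word for $x$, then $\nabla_x$ occurs once in $\cB_\us$, and the other factors have smaller length.
\end{corollary}
\begin{proof}
Let $\cB$ be $\cB_s$ or one of its duals. Up to $\Pic\fA$, it is an extension of $\one$ and $\nabla_s$, and also an extension of $\one$ and $\nabla_s^{-1}$. Use the first if $xs>x$ and the second if $xs<x$. In both cases $\nabla_x*\cB$ is an extension of $\nabla_x$ and $\nabla_{xs}$.
\end{proof}

\section{The Friedman--Morgan section}
In this section $R$ is a discrete valuation ring, with uniformizer $\varpi$. We construct a section of $\cM$ in codimension one. A superscript $\rig$ denotes rigidification along $C$. Complexes on which $C$ acts trivially are the same as complexes on the rigidified stack.

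\subsection{Reminder on the parabolic construction}
Over $\bC$, let $c=\exp(2\pi i\nu)\in C$. The main theorem of \cite{FM} and its corollary provide a maximal parabolic subgroup $L_1N_1$ of $H^\der/\langle c\rangle$ and an $L_1$-bundle $\eta$ with the following properties. The set $\bA=H^1(E,N_1(\eta))$ is an affine space carrying a universal family, and the connected center of $L_1$ acts on it linearly with positive weights. Its non-zero points give semistable bundles of topological type $c$. The resulting map from the weighted projective space to their coarse moduli space is an isomorphism. Up to a common factor, the weights are the sums over $c$-orbits of the coroot integers on the extended Dynkin diagram.

We translate this to our setting. The stack $\cM$ differs from the stack considered in \cite{FM} by twisting with $\langle c\rangle$-torsors. As $c\in L^\der$, such twists act trivially on $\fA$, so the two coarse spaces agree. Lift $L_1$ and $\eta$ to $H$, and let $C_1$ be the center of $L_1\cap H^\der$. We obtain a map $[(\bA\setminus0)/C_1]\to\cM$.

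The group $C_1/C\cong\Gm$ acts with weight one on the first graded piece of $N_1$, which has non-zero $H^1$. So its weights on $\bA$ have no common factor. For the pairs in our table they are the coroot integers of the extended diagram of $G$; for example, they are $(1,1,2)$ for $G_2$ and $(1,1,2,2,3)$ for $F_4$. These integers remain coprime when any one is omitted. So $C_1/C$ acts freely away from codimension two. We conclude:
\begin{itemize}
\item[(FM)] The map $\cM^\rig\to\fA/W$ has a section away from codimension two. The pull-back of the gerbe $\cM\to\cM^\rig$ carries line bundles of all $C$-weights.
\end{itemize}
The line bundles come from characters of $C_1$. By spreading out and specializing, (FM) holds over every algebraically closed field of characteristic zero.

\subsection{The integral form}
\begin{prop}\label{prop:section}
After a finite extension of $R$, there are a regular open subscheme $U\subseteq\fA/W$ with complement of codimension at least two, and a map $\sigma:U\to\cM^\rig$, such that the following hold.
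\begin{enumerate}
\item The gerbe $\cU=U\times_{\cM^\rig}\cM$ carries line bundles of all $C$-weights.
\item The preimage $\fA^\circ\subseteq\fA$ of $U$ is flat over $U$, and $q$ induces isomorphisms $U\times_{\cM^\rig}X^\rig\cong\fA^\circ$ and $U\times_{\cM^\rig}X_s^\rig\cong\fA^\circ/s$ for $s\in S$.
\end{enumerate}
\end{prop}
\begin{proof}
Extending $R$, we may assume that (FM) holds over $F$. We first extend $\sigma$ across the generic point $\zeta$ of the special fiber.

Over the open set where $W$ acts freely, Lemmas~\ref{lem:basic}(3) and~\ref{lem:Bruhat} show that $X=X_L$, and that this stack is a $W$-torsor over an open substack of $\cM$. So near $\zeta$ the stack $\cM^\rig$ is a gerbe over $\fA/W$. It is banded by a torus $J$ that is split by the $W$-cover.

Over the strict henselization at $\zeta$ the gerbe has a section. By Hilbert's Theorem 90, this section is generically isomorphic to $\sigma$. Hence the extensions of $\sigma$ across $\zeta$ form an \'etale torsor under the cocharacter lattice of $J$. Its class lies in $H^1(\zeta,\mathbb X_*(J))=H^1(W,\mathbb X_*(J))$, which is killed by $|W|$. Adjoining a $|W|$-th root of $\varpi$ multiplies the class by $|W|$, and then $\sigma$ extends. We obtain $U$ and $\sigma$. Line bundles extend over the regular stack $\cU$, so (1) holds.

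Write $Y$ and $Y_s$ for the two fiber products in (2). They are proper over $U$. We may shrink $U$ in codimension two, so it suffices to prove (2) over each point $u$ of codimension one. The claim is clear where $W$ acts freely. In the remaining case $u$ has characteristic zero. Each point $a\in\fA$ above $u$ then lies on $D_\alpha$ for exactly one positive root $\alpha$, and has inertia group $\langle s_\alpha\rangle$.

Suppose that $a\in D_s$ with $s\in S$. Above the image $\bar a\in\fA/s$, the tangent complex $R\Gamma(E,\fh/\fp_s)$ of $X_s\to\cM$ vanishes, by Lemma~\ref{lem:basic}(3). The map $\fA/s\to\fA/W$ is also \'etale at $\bar a$. Hence $Y_s\to\fA/s$ is \'etale above $\bar a$. It follows that $X_s\to\fA/s$ is smooth at the images of these points, and so $X_s\times_{\fA/s}\fA$ is regular there. In the local model of Lemma~\ref{lem:model}, these points are therefore not scalar matrices.

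Scalar matrices occur only over $D_s$. So over $u$ we have $Y=Y_s\times_{\fA/s}\fA$ for every $s\in S$. The set of points $a$ over $u$ above which $Y\to\fA$ is \'etale is consequently $W$-stable. It is non-empty, because some $a$ lies on the divisor of a simple root. Thus $Y\to\fA$ and $Y_s\to\fA/s$ are proper, \'etale, and birational over $u$. They are isomorphisms there.
\end{proof}

\section{The equivalences}
In this section we prove Theorems~\ref{thm:A} and~\ref{thm:B}. Given $E$ over $k$, lift it to the Witt vectors of $k$, or to $k[\![\varpi]\!]$ in characteristic zero. Let $R$ be an extension as in Proposition~\ref{prop:section}.

\subsection{Restriction to the section}\label{subsec:kappa}
Pull-back along $\sigma$ is a functor $\kappa$ from $\cC$ to complexes on $\fA^\circ\times_U\fA^\circ$, which we view as complexes of $\cS$-bimodules. By proper base change, $\kappa$ is monoidal. For $s\in S$ we have $\kappa(\cB_s)=B_s$, by Proposition~\ref{prop:section}(2).

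Pulling back to $\cU$ extends $\kappa$ to objects of any $C$-weight. It sends each element of $\Pi$ to a line bundle on the gerbe over the graph of an element of $W$. We have $\Pic\fA^\circ=\Pic\fA$. By Proposition~\ref{prop:section}(1), we can therefore multiply $b$ by a line bundle on $\fA$ so that $\kappa(b)$ is pulled back from $\cU$. We fix this choice. Line bundles from $\cU$ are central, so $\kappa(\cB_{s_0})$ is the conjugate of $B_s$ by an element of $W$. That is, $\kappa(\cB_{s_0})\cong B_{s_0}$.

Next we recover the grading. Over $K$, the stack $\cZ^\rig$ is a disjoint union of $|W|$ copies of the classifying stack of $C_L/C$. The category is semisimple there, with simple objects $\cO(\lambda)*\nabla_w$ for $\lambda\in\Lambda$ and $w\in W$. Over $K$ we also have $\nabla_s\cong\nabla_s^{-1}$, so the homomorphism of Theorem~\ref{thm:braid} factors through $W_\aff$. Hence the simple objects are the $\nabla_x$, $x\in W_\aff$, and $\nabla_x*\nabla_y\cong\nabla_{xy}$.

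The isotypic decomposition gives a $W_\aff$-grading on $K\otimes\kappa(\cF)$. It is functorial and compatible with convolution, and $K\otimes\kappa(\nabla_x)=K_x$. By \eqref{eq:tri}, it is the grading of \S\ref{sec:Hecke} on $\kappa(\cB_\us)=B_\us$.

In the same way, restriction to $\fA^\circ$ sends $D^b\Coh(X)_0$ to complexes of $\cS$-modules, graded over $K$ by the weights $\Lambda=W_\aff/W$. This is a functor of module categories. It sends $\cB_\us*\cO_X$ to $B_\us$ with the coarser grading.

\begin{theorem}\label{thm:Hom}
Over $R$ and over $k$, there are isomorphisms
\[\RHom(\cB_\us,\cB_\ut)\cong\cH_\Fl(\us,\ut),\qquad \RHom(\cB_\us*\cO_X,\cB_\ut*\cO_X)\cong\cH_\Gr(\us,\ut).\]
They respect composition, and they take convolution to the tensor product.
\end{theorem}
\begin{proof}
Work over $R$, and let $\cF$ be $\nabla$-filtered. By Corollary~\ref{cor:finite} and Theorem~\ref{thm:braid}, $\RHom(\one,\cF)$ is a vector bundle in degree zero. Also $\kappa(\cF)$ is a bimodule in degree zero, locally free on either side. We claim that
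\begin{equation}\label{eq:ff}
\kappa:\RHom(\one,\cF)|_{\fA^\circ}\to\sHom_{\rm gr}(\cS,\kappa(\cF))
\end{equation}
is an isomorphism, where the target consists of maps preserving the grading. For $\cF=\nabla_x$, both sides vanish if $x\ne1$, and they are the same line bundle if $x=1$. On extensions of $\nabla$-filtered objects the source is exact and the target is left exact. The five lemma proves the claim.

By Corollary~\ref{cor:filt}, we may take $\cF=\cB_\ut*\cB_\us^\vee$. A monoidal functor preserves duals. So $\RHom(\cB_\us,\cB_\ut)$ is a vector bundle in degree zero, and $\kappa$ identifies it with $\cH_\Fl(\us,\ut)$ over $\fA^\circ$. The latter is a vector bundle by Proposition~\ref{prop:conv}. The complement of $\fA^\circ$ has codimension at least two in the regular scheme $\fA$, so the isomorphism extends uniquely to $\fA$. The compatibilities hold on $\fA^\circ$ because $\kappa$ is a monoidal functor, and hence they hold everywhere.

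We turn to the Grassmannian. For $x\in W$, the object $\nabla_x*\cO_X$ is a line bundle from $\fA$. For $x\notin W$, it has non-zero weight over $K$, and the second vanishing in Theorem~\ref{thm:braid} applies. So $\RHom(\cO_X,\cF*\cO_X)$ is a vector bundle in degree zero, and the analogue of \eqref{eq:ff} holds. Over each $W$-stable open set,
\[R\Hom(\cB_\us*\cO_X,\cB_\ut*\cO_X)\cong R\Hom(\cO_X,{}^\vee\cB_\us*\cB_\ut*\cO_X).\]
Hence the left side is concentrated in degree zero on affine opens, and its $H^0$ is unchanged on intersecting with $\fA^\circ$. Over $\fA^\circ$ it is identified with $\cH_\Gr(\us,\ut)$, and we conclude as before.

Finally, $\RHom$ commutes with derived reduction modulo $\varpi$. So do the sheaves $\cH_\Fl$ and $\cH_\Gr$, by Proposition~\ref{prop:conv}. This gives the theorem over $k$.
\end{proof}

\subsection{Generation}
From now on we work over $k$.

\begin{lemma}\label{lem:gen}
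The category $D^b\Coh(\cZ_w)_0$ is generated by the bundles $V\otimes\cO(\lambda)$, with $\lambda\in\Lambda$ and $V$ a vector bundle on $\fA$. In particular this holds for $\cZ_1=X$.
\end{lemma}
\begin{proof}
Choose a cocharacter of $C_L$ that contracts $N$. Conjugation by it defines a map $[\bA^1/\Gm]\times\cZ_w\to\cZ_w$. This map is the identity over the open point, and over the origin it factors through $X_L$. Since $\cZ_w$ is smooth, its bounded coherent complexes are perfect. By the Rees construction, each of them has a finite filtration whose associated graded is pulled back from $X_L$. On $X_L$ the claim follows from Lemma~\ref{lem:basic}(2).
\end{proof}

\begin{theorem}\label{thm:equiv}
The functors $\bigoplus_\us\RHom(\cB_\us,-)$ and $\bigoplus_\us\RHom(\cB_\us*\cO_X,-)$ are equivalences
\[D^b\Coh(\cZ)_0\cong\Perf(\cH_\Fl),\qquad D^b\Coh(X)_0\cong\Perf(\cH_\Gr).\]
\end{theorem}
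\begin{proof}
By Theorem~\ref{thm:Hom}, the derived endomorphism algebras are $\cH_\Fl$ and $\cH_\Gr$, concentrated in degree zero. The functors send $V*\cB_\us$ and $V*\cB_\us*\cO_X$ to $V\otimes e_\us\cH$, and they are fully faithful on these objects. It remains to show that these objects generate.

Let $\cC'\subseteq\cC$ be generated by the $V*\cB_\us$. By Corollary~\ref{cor:filt} and induction on length, $\cC'$ is also generated by the $V*\nabla_x$. It is thus stable under right convolution with the $\cB_s$ and with $\Pic\fA$, and so with the $\nabla_s^{\pm1}$. By Theorem~\ref{thm:braid}, it contains $V*\cO(\lambda)*\nabla_w$ for all $\lambda\in\Lambda$ and $w\in W$. Convolving with $\cO_X$ and using Lemma~\ref{lem:gen} settles the case of $X$.

Order $W$ by the dimension of $PwP/P$, breaking ties arbitrarily. The resulting unions of strata $\cZ_{<w}\subseteq\cZ_{\le w}$ are closed. For a reduced word of $w$, the object $\nabla_w$ is, up to $\Pic\fA$, the direct image of the structure sheaf of $\overline\cZ_{s_1}\times_X\cdots\times_X\overline\cZ_{s_n}$. It is supported on $\cZ_{\le w}$. Away from $\cZ_{<w}$, this fiber product is $\cZ_{s_1}\times_X\cdots\times_X\cZ_{s_n}=\cZ_w$, because $Ps_1P\times^P\cdots\times^PPs_nP\cong PwP$.

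By Lemma~\ref{lem:gen} and d\'evissage, the restrictions of the $V*\cO(\lambda)*\nabla_w$ generate the objects of $D^b\Coh(\cZ\setminus\cZ_{<w})_0$ supported on $\cZ_w$. These objects form the Verdier quotient of the complexes supported on $\cZ_{\le w}$ by those supported on $\cZ_{<w}$. Induction on $w$ gives $\cC'=\cC$.
\end{proof}

Together with Proposition~\ref{prop:conv}, this completes the proof of Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Miscellaneous discussions}
\subsection{The appearance of $H$}
Take $k=\bC$ and $a\in\fA$. By the localization theorem, elliptic cohomology near $a$ is controlled by the subgroup of $G$ with roots $\{\alpha\mid\alpha(a)=0\}$. The proof of Lemma~\ref{lem:basic}(3) shows that the automorphism group of the polystable $H$-bundle over $a$ has roots $\{\alpha^\vee\mid\alpha(a)=0\}$. So $\cM$ realizes the dual root system at every point at once.

Bundles for the Langlands dual group cannot do this. In type $G_2$, there is a point $a$ at which exactly the long roots vanish. Their coroots do not form a closed subsystem, so they are not the roots of a subgroup of the dual group.

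\subsection{Loop rotation and ring spectra}
The pavings in Proposition~\ref{prop:conv} are stable under loop rotation. Hence the sheaves $\Xi_{T\times S^1}$ are vector bundles on $\fA\times E$, and they form flat deformations of $\cH_\Fl$ and $\cH_\Gr$. By Theorem~\ref{thm:equiv}, the derived categories of $\cZ^\rig$ and $X^\rig$ acquire deformations depending on a point $t\in E$. We do not identify the deformed categories here.

Our categories are built from the homotopy sheaves of elliptic cohomology, as are the algebras of \cite{GKV95,ZZ}. We do not claim an equivalence at the level of module spectra. That would require a lift of $\cZ$ to spectral algebraic geometry.

\begin{thebibliography}{GKV97}
\bibitem[Ab21]{Abe} N.~Abe, {\em A bimodule description of the Hecke category}, Compos. Math. {\bf 157} (2021), 2133--2159.

\bibitem[ABG04]{ABG} S.~Arkhipov, R.~Bezrukavnikov, and V.~Ginzburg, {\em Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. {\bf 17} (2004), 595--678.

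\bibitem[BN15]{BN} D.~Ben-Zvi and D.~Nadler, {\em Elliptic Springer theory}, Compos. Math. {\bf 151} (2015), 1568--1584.

\bibitem[Be16]{Be} R.~Bezrukavnikov, {\em On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES {\bf 123} (2016), 1--67.

\bibitem[BR12]{BR12} R.~Bezrukavnikov and S.~Riche, {\em Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012), 535--599.

\bibitem[BR24]{BR24} R.~Bezrukavnikov and S.~Riche, {\em On two modular geometric realizations of an affine Hecke algebra}, arXiv:2402.08281.

\bibitem[BO95]{BO} A.~Bondal and D.~Orlov, {\em Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.

\bibitem[BK26]{BK} E.~Bouaziz and A.~A.~Khan, {\em Equivariant elliptic cohomology via loop spaces}, arXiv:2611.05707.

\bibitem[CK18]{CK} S.~Cautis and J.~Kamnitzer, {\em Quantum K-theoretic geometric Satake: the $\SL_n$ case}, Compos. Math. {\bf 154} (2018), 275--327.

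\bibitem[De23]{Dev} S.~K.~Devalapurkar, {\em Chromatic aberrations of geometric Satake over the regular locus}, arXiv:2303.09432.

\bibitem[DT25]{DT} G.~Dhillon and J.~Taylor, {\em Tame local Betti geometric Langlands}, arXiv:2501.14157.

\bibitem[Do11]{Do} C.~Dodd, {\em Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras}, arXiv:1108.4028.

\bibitem[Fr16]{Fr16} D.~Fr\u a\c til\u a, {\em On the stack of semistable $G$-bundles over an elliptic curve}, Math. Ann. {\bf 365} (2016), 401--421.

\bibitem[Fr17]{Fr17} D.~Fr\u a\c til\u a, {\em Revisiting the moduli space of semistable $G$-bundles over elliptic curves}, arXiv:1703.09959.

\bibitem[FM00]{FM} R.~Friedman and J.~W.~Morgan, {\em Holomorphic principal bundles over elliptic curves II: the parabolic construction}, arXiv:math/0006174.

\bibitem[GM23]{GM} D.~Gepner and L.~Meier, {\em On equivariant topological modular forms}, Compos. Math. {\bf 159} (2023); arXiv:2004.10254.

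\bibitem[GKV95]{GKV95} V.~Ginzburg, M.~Kapranov, and E.~Vasserot, {\em Elliptic algebras and equivariant elliptic cohomology}, arXiv:q-alg/9505012.

\bibitem[GKV97]{GKV97} V.~Ginzburg, M.~Kapranov, and E.~Vasserot, {\em Residue construction of Hecke algebras}, Adv. Math. {\bf 128} (1997), 1--19.

\bibitem[HL15]{HL} D.~Halpern-Leistner, {\em The derived category of a GIT quotient}, J. Amer. Math. Soc. {\bf 28} (2015), 871--912.

\bibitem[Lu09]{Lu} J.~Lurie, {\em A survey of elliptic cohomology}, Algebraic topology, Abel Symp. {\bf 4}, Springer, 2009, 219--277.

\bibitem[MR18]{MR} C.~Mautner and S.~Riche, {\em Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. {\bf 20} (2018), 2259--2332.

\bibitem[Po03]{Po} A.~Polishchuk, {\em Abelian varieties, theta functions and the Fourier transform}, Cambridge Tracts in Math. {\bf 153}, Cambridge University Press, 2003.

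\bibitem[RR84]{RR} S.~Ramanan and A.~Ramanathan, {\em Some remarks on the instability flag}, Tohoku Math. J. {\bf 36} (1984), 269--291.

\bibitem[Sc97]{Sch} C.~Schweigert, {\em On moduli spaces of flat connections with non-simply connected structure group}, Nuclear Phys. B {\bf 492} (1997), 743--755.

\bibitem[ST23]{ST} N.~Sibilla and P.~Tomasini, {\em Equivariant elliptic cohomology and mapping stacks}, arXiv:2303.10146.

\bibitem[Su99]{Sun} X.~Sun, {\em Remarks on semistability of $G$-bundles in positive characteristic}, Compos. Math. {\bf 119} (1999), 41--52.

\bibitem[Te00]{Te} C.~Teleman, {\em The quantization conjecture revisited}, Ann. of Math. {\bf 152} (2000), 1--43.

\bibitem[ZZ22]{ZZ} G.~Zhao and C.~Zhong, {\em Representations of the elliptic affine Hecke algebras}, Adv. Math. {\bf 395} (2022), 108077; arXiv:1507.01245.
\end{thebibliography}
\end{document}
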